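\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks, linkcolor=red, citecolor=blue]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\GTop}{\mathrm{G/Top}}

\numberwithin{equation}{section}

\begin{document}

\title{Self-equivalences of simply connected manifolds\\ and normalizer quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite group $T$ is the group of self-homotopy equivalences of a closed simply connected manifold of dimension $26$, and also the topological mapping class group of the same manifold. This settles Kahn's realization problem for finite groups in the class of finite complexes. The proof has two steps. A description of $T$ as a normalizer quotient of a symmetric group, due to Entin and Tsang, is converted into a bilinear and a trilinear form over $\F_p$ with common symmetry group $T$. These forms are then realized, through a Steenrod operation and the cup product, on a rational homology sphere whose self-equivalences are determined by their action on cohomology.
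\end{abstract}

\maketitle

\section{Introduction}

An old problem, studied by Kahn \cite{Kah76} and surveyed in \cite{Ark90}, asks which groups occur as the group of self-homotopy equivalences of a simply connected space. For finite groups its most concrete form is this: does every finite group occur for a simply connected \emph{finite} CW complex? We show that it does, and that the complex can be a closed manifold whose dimension does not depend on the group.

\begin{defi}
For a simply connected CW complex $X$, let $\E(X)$ be the group of homotopy classes of homotopy equivalences $X\to X$ (based and free classes agree here). For a closed manifold $M$, let $\MCG(M)$ be the group of isotopy classes of all homeomorphisms $M\to M$.
\end{defi}

\begin{thm}\label{thm: main}
For every finite group $T$ there is a closed simply connected smooth manifold $M$ of dimension $26$ with $\MCG(M)\cong\E(M)\cong T$.
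\end{thm}

The closest earlier result is the theorem of Costoya and Viruel \cite{CV14} that every finite group is $\E(X)$ for a rational elliptic space $X$. Their spaces can be taken to be rationalizations of closed manifolds, but they are not finite complexes, and rationalization changes the group $\E$. The $p$-local spaces used by Benkhalifa \cite{Ben22} to realize arbitrary groups are not finite complexes either. Finite complexes were constructed by Oka \cite{Oka80} for many finite cyclic groups and by Maruyama \cite{Mar94} for $\Z$. Costoya, M\'endez and Viruel \cite{CMV20} examined complexes with cells in three consecutive dimensions and found obstructions to realizing all groups by them. For aspherical manifolds and free homotopy classes the question is one about outer automorphisms of the fundamental group, and hyperbolic manifolds answer it \cite{Koj88, BL05}. As far as we know, the simply connected case was open for finite complexes, and so was the corresponding question for mapping class groups.

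Our method also yields infinitely many examples, of arbitrarily high connectivity.

\begin{cor}\label{cor: main}
Let $T$ be a finite group and $p\ge5$ a prime. There are infinitely many homotopy types of closed $(2p-3)$-connected smooth manifolds $M$ of dimension $6p-4$ with $\MCG(M)\cong\E(M)\cong T$.
\end{cor}

We do not claim that $26$ is the least possible dimension, and we do not determine the groups of smooth isotopy classes of diffeomorphisms.

Both statements rest on a computation of $\E(M)$ and $\MCG(M)$ for a family of manifolds built from linear algebra over $\F_p$. To state it we need some notation. Throughout the paper
$$p\ge 5\text{ is a prime},\qquad n=2p-2,\qquad d=3n+2.$$
Unless other coefficients are shown, homology is taken with coefficients in $\Z$ and cohomology with coefficients in $\F_p$. We write $\beta$ for the Bockstein and $P^1$ for the first Steenrod power, which has degree $n$.

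\begin{defi}
A \emph{pair of forms} on a finite-dimensional $\F_p$-vector space $W\ne0$ consists of a symmetric bilinear form $b$ and an alternating trilinear form $\phi$. Its symmetry group is
$$\Aut^\pm(b,\phi)=\{g\in\GL(W):\ (g^*b,g^*\phi)=(\varepsilon b,\varepsilon\phi)\text{ for some }\varepsilon\in\{\pm1\}\}.$$
The pair is \emph{centerless} if $\phi(x,\cdot,\cdot)\neq0$ for every $x\neq0$. It is \emph{permutational} if every symmetry has $\varepsilon=1$ and there is a basis of $W$ which every symmetry permutes.
\end{defi}

\begin{thm}\label{thm: forms}
Let $(b,\phi)$ be a centerless permutational pair of forms on $W$. There are a closed oriented $(n-1)$-connected smooth $d$-manifold $M$ and an identification $H^n(M)=W$ such that
\begin{equation}\label{eq: forms}
b(x,y)=\langle\beta x\cdot P^1\beta y,[M]\rangle,\qquad \phi(x,y,z)=\langle x\cdot\beta y\cdot\beta z,[M]\rangle,
\end{equation}
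and such that the natural homomorphisms $\MCG(M)\to\E(M)\to\Aut^\pm(b,\phi)$ are isomorphisms.
\end{thm}

The second homomorphism sends $h$ to $(h^*)^{-1}$, and the sign $\varepsilon$ is the degree of $h$.

Theorem \ref{thm: main} is obtained as follows. Entin and Tsang \cite{ET24} proved that every finite group $T$ is a \emph{normalizer quotient} $N_{S_m}(H)/H$ of a symmetric group. Since $S_m$ has two generators, this exhibits $T$ as the full symmetry group of a set with two permutations, namely $S_m/H$. We encode this structure in a pair of forms. (A graph supplied by Frucht's theorem \cite{Fru39} could be encoded similarly.) One step here resembles the mechanism behind \cite[Theorem 2]{ET24}: the symmetries of a product of centerless indecomposable factors must permute the factors. In \cite{ET24} the product is the inner holomorph $G\times G$ of a group $G$, while for us it is a direct sum $\phi$ of volume forms. The form $b$ then removes the symmetries inside each factor. The last ones to go are the scalars, which are excluded because $b$ and $\phi$ have different weights. We take $n=2p-2$ so that both forms can be read off the same fundamental class.

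For Theorem \ref{thm: forms} we realize the forms by a framed bordism class over an Eilenberg--MacLane space and simplify a representative by surgery, in the spirit of Kreck \cite{Kre99}. The use of a rigid cup product to restrict the symmetries of a simply connected manifold goes back to Puppe \cite{Pup95}. The main difficulty in our problem is to exclude self-equivalences which are invisible in cohomology. For our manifolds the homotopy groups that would produce them are zero.

The forms attached to a normalizer quotient are described in \S\ref{sec: forms}. The manifold of Theorem \ref{thm: forms} is built in \S\ref{sec: manifold}, and its self-equivalences and homeomorphisms are determined in \S\ref{sec: equivalences}. Theorem \ref{thm: main} and Corollary \ref{cor: main} follow in \S\ref{sec: derivation}.

\section{The forms attached to a normalizer quotient}\label{sec: forms}

Let $S$ be a finite group generated by two elements $\sigma,\tau$, let $H\le S$, and put $\Omega=S/H$. The permutations of $\Omega$ that commute with $\sigma$ and $\tau$ are the automorphisms of the $S$-set $\Omega$. These are the maps $sH\mapsto sa^{-1}H$ with $a\in N_S(H)$, so they form a group
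$$C\cong N_S(H)/H.$$

For $0\le t\le3$ let $D_t$ be the diagonal $3\times3$ matrix over $\F_p$ whose first $t$ diagonal entries are $1$ and whose other entries are $0$. Thus $D_3$ is the identity matrix. Let $J$ be the $3\times3$ matrix with all entries $1$.

\begin{defi}\label{def: forms}
Put $I=\Omega\times\{0,1,2,3\}$, and call $t$ the \emph{type} of $(\omega,t)\in I$. Let $W=\bigoplus_{i\in I}W_i$, where each $W_i$ is a copy of $\F_p^3$, and set
$$\phi(x,y,z)=\sum_{i\in I}\det(x_i,y_i,z_i),\qquad b(x,y)=\sum_{i,j\in I}x_i^{\top}B_{ij}\,y_j.$$
Here $B_{ii}=D_t$ if $i$ has type $t$, and for $i\ne j$
$$B_{ij}=\begin{cases}
D_3&\text{if }\{i,j\}=\{(\omega,3),(\omega,t)\}\text{ with }t\in\{0,1,2\},\\
D_3&\text{if }\{i,j\}=\{(\omega,0),(\sigma\omega,1)\}\text{ or }\{(\omega,0),(\tau\omega,2)\},\\
J&\text{if }\{i,j\}=\{(\omega,1),(\omega,2)\},\\
0&\text{otherwise},
\end{cases}$$
where $\omega$ ranges over $\Omega$.
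\end{defi}

The matrices $B_{ij}=B_{ji}$ are symmetric, so $(b,\phi)$ is a pair of forms. We first show that $\phi$ remembers its indecomposable summands.

\begin{lem}\label{lem: factors}
The pair $(b,\phi)$ is centerless, and every $g\in\GL(W)$ with $g^*\phi=\pm\phi$ permutes the subspaces $W_i$.
\end{lem}

\begin{proof}
The rank of the bilinear form $\phi(x,\cdot,\cdot)$ is twice the number of indices $i$ with $x_i\ne0$. This gives the first assertion and shows that $g$ preserves $\bigcup_iW_i$. The sum of two nonzero vectors from different summands is not in this union, so a subspace contained in the union lies in a single $W_j$. Apply this to $g(W_i)$.
\end{proof}

\begin{lem}\label{lem: symmetries}
The pair $(b,\phi)$ is permutational and $\Aut^\pm(b,\phi)\cong N_S(H)/H$.
\end{lem}

\begin{proof}
An element $c\in C$ acts on $W$ by sending $W_{(\omega,t)}$ to $W_{(c\omega,t)}$ by the identity matrix. This action is faithful, permutes the standard basis, and preserves $b$ and $\phi$. We show that it accounts for all symmetries.

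Let $g$ be a symmetry with sign $\varepsilon$. By Lemma \ref{lem: factors} there is a permutation $\pi$ of $I$ such that $g$ maps $W_i$ to $W_{\pi i}$, say by the matrix $g_i$. Then
\begin{equation}\label{eq: blocks}
\det g_i=\varepsilon,\qquad g_i^\top B_{\pi i,\pi j}\,g_j=\varepsilon B_{ij}\qquad(i,j\in I).
\end{equation}
Comparing ranks for $i=j$, we see that $\pi$ preserves types. Call distinct indices $i,j$ \emph{adjacent} if $B_{ij}\ne0$. By \eqref{eq: blocks}, $\pi$ also preserves adjacency. For $t\le2$ the only index of type $3$ adjacent to $(\omega,t)$ is $(\omega,3)$. Hence $\pi(\omega,t)=(c\omega,t)$ for a permutation $c$ of $\Omega$ which does not depend on $t$. The only indices of types $1$ and $2$ adjacent to $(\omega,0)$ are $(\sigma\omega,1)$ and $(\tau\omega,2)$. Hence $c$ commutes with $\sigma$ and $\tau$. Thus $c\in C$, and $B_{\pi i,\pi j}=B_{ij}$ for all $i,j$.

Now fix $\omega$ and put $u=g_{(\omega,3)}$. Equation \eqref{eq: blocks} with $i=(\omega,3)$ gives $u^\top g_{(\omega,t)}=\varepsilon D_3$ for all four values of $t$. Therefore $u^\top=\varepsilon u^{-1}$ and $g_{(\omega,t)}=u$ for every $t$. Next, \eqref{eq: blocks} with $i,j\in\{(\omega,1),(\omega,2)\}$ shows that $u$ commutes with $D_1$, $D_2$ and $J$. The first two conditions make $u$ diagonal, and the third then makes it a scalar $\lambda$. We have $\lambda^2=\varepsilon$ because $u^\top=\varepsilon u^{-1}$, and $\lambda^3=\det u=\varepsilon$. So $\lambda=\varepsilon=1$, and $g$ is the symmetry defined by $c$.
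\end{proof}

\section{Manifolds with prescribed forms}\label{sec: manifold}

In this section and the next, $(b,\phi)$ is any centerless permutational pair of forms on a space $W$. Let $V$ be the dual of $W$ and put $K=K(V,n)$, so that $H^n(K)=W$. We write $d=2k$. Since $p\ge5$, we have
\begin{equation}\label{eq: numerics}
n\ge8,\qquad 4\mid n,\qquad k\text{ is odd},\qquad n+5\le k\le 2n-3.
\end{equation}

Two classical computations will be used. The first is Cartan's description of the cohomology of $K_1=K(\F_p,n)$ (see \cite[\S4.L]{Hat02}). If $\iota$ is the fundamental class, then $\iota$ and $\beta\iota$ span the reduced cohomology in degrees below $2n$, and $\beta P^1\beta\iota\ne0$. The reduced homology groups of $K$ are finite $p$-groups and $H_{n+1}(K)=0$, so it follows that
\begin{equation}\label{eq: homology of K}
H_n(K)=V,\qquad H_i(K)=0\quad(n<i<2n).
\end{equation}
The second concerns the stable stems \cite[Chapter XIII]{Tod62}:
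\begin{equation}\label{eq: stems}
\text{for }0<j<3n-1,\qquad \pi_j^s\otimes\Z_{(p)}\cong\begin{cases}\Z/p&\text{if }j=n-1\text{ or }j=2n-1,\\0&\text{otherwise,}\end{cases}
\end{equation}
and the generator in degree $n-1$ is detected by $P^1$.

We write $\pi_*^s(Z)$ for the reduced stable homotopy groups of a space $Z$. Cohomology classes are evaluated on them through the Hurewicz map. For $\xi\in\pi_d^s(Z)$ and $x,y,z\in H^n(Z)$ put
$$b_\xi(x,y)=\langle\beta x\cdot P^1\beta y,\xi\rangle,\qquad\phi_\xi(x,y,z)=\langle x\cdot\beta y\cdot\beta z,\xi\rangle.$$
These forms are additive in $\xi$ and natural in $Z$.

\begin{lem}\label{lem: symmetric}
The form $b_\xi$ is symmetric and the form $\phi_\xi$ is alternating.
\end{lem}

\begin{proof}
The images of the stable operations $\beta$ and $P^1$ vanish on $\xi$. Since $n$ is even,
$$P^1(\beta x\cdot\beta y)=\beta x\cdot P^1\beta y-\beta y\cdot P^1\beta x,\qquad \beta(x\cdot y\cdot\beta z)=y\cdot\beta x\cdot\beta z+x\cdot\beta y\cdot\beta z.$$
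So $b_\xi$ is symmetric and $\phi_\xi$ is skew in its first two arguments. It is skew in the last two because $\beta y$ and $\beta z$ have odd degree. As $p$ is odd, $\phi_\xi$ is alternating.
\end{proof}

\begin{lem}\label{lem: spherical}
Let $Z$ be a $(2n-1)$-connected space whose reduced homology groups are finite $p$-groups. If $\theta\in H^d(Z)$ satisfies $\beta\theta\notin\beta P^1H^{2n+2}(Z)$, then $\langle\theta,\xi\rangle=1$ for some $\xi\in\pi_d^s(Z)$.
\end{lem}

\begin{proof}
Choose $c\in H_{d+1}(Z;\F_p)$ which annihilates $\beta P^1H^{2n+2}(Z)$ but not $\beta\theta$. Let $a\in H_d(Z)$ be the integral Bockstein of $c$. Then $\langle\eta,a\rangle=\pm\langle\beta\eta,c\rangle$ for all $\eta\in H^d(Z)$, so $a$ annihilates $P^1H^{2n+2}(Z)$ but not $\theta$.

Consider the Atiyah--Hirzebruch spectral sequence $\widetilde H_i(Z;\pi_j^s)\Rightarrow\pi_{i+j}^s(Z)$. The differentials of $a$ lie in subquotients of the groups $\widetilde H_{d-j-1}(Z;\pi_j^s)$ with $j>0$. By connectivity these vanish for $j>n+1$, and by \eqref{eq: stems} only $j=n-1$ remains. Up to a unit, that differential is reduction modulo $p$ followed by the dual of $P^1$, so it vanishes on $a$. Hence $a$ is the Hurewicz image of a stable class, and a multiple of this class has the required property.
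\end{proof}

For $g\in\GL(W)$ let $\bar g:K\to K$ be the map, unique up to homotopy, which induces $g$ on $H^n(K)$.

\begin{lem}\label{lem: class}
There is $\xi\in\pi_d^s(K)$ such that $b_\xi=b$, $\phi_\xi=\phi$, and $\bar g_*\xi=\xi$ for all $g\in\Aut^\pm(b,\phi)$.
\end{lem}

\begin{proof}
First take $Z=K_1\wedge K_1$ and $\theta=\beta\iota\otimes P^1\beta\iota$. The group $H^{2n+2}(Z)$ is spanned by $\beta\iota\otimes\beta\iota$, and the classes
$$\beta\theta=-\beta\iota\otimes\beta P^1\beta\iota,\qquad \beta P^1(\beta\iota\otimes\beta\iota)=\beta P^1\beta\iota\otimes\beta\iota-\beta\iota\otimes\beta P^1\beta\iota$$
are linearly independent. So Lemma \ref{lem: spherical} applies. It also applies to $Z=K_1\wedge K_1\wedge K_1$ and $\theta=\iota\otimes\beta\iota\otimes\beta\iota$, since in this case $H^{2n+2}(Z)=0$ and $\beta\theta\ne0$.

A product splits stably as the wedge of the smash products of its nonempty sets of factors. The two classes just obtained therefore lift to classes $\delta\in\pi_d^s(K_1^2)$ and $\gamma\in\pi_d^s(K_1^3)$ which project to zero in every proper subproduct. Let $\iota_1,\iota_2,\iota_3$ be the fundamental classes of the factors. Then
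$$b_\delta(\iota_1,\iota_2)=1,\qquad b_\delta(\iota_1,\iota_1)=b_\delta(\iota_2,\iota_2)=0,\qquad b_\gamma=0,\qquad\phi_\gamma(\iota_1,\iota_2,\iota_3)=1.$$
Also $\phi_\delta=0$, being an alternating trilinear form on a plane by Lemma \ref{lem: symmetric}.

Let $(w_i)$ be a basis of $W$ permuted by $\Aut^\pm(b,\phi)$, and let $(v_i)$ be the dual basis of $V$. Let $\delta_{ij}\in\pi_d^s(K)$ be the image of $\delta$ under the map induced by $\F_p^2\to V$, $(s,t)\mapsto sv_i+tv_j$. Define $\gamma_{ijl}$ similarly from $\gamma$ and $v_i,v_j,v_l$. By naturality, the forms of $\delta_{ij}$ are $(v_i\otimes v_j+v_j\otimes v_i,\,0)$ and those of $\gamma_{ijl}$ are $(0,\,v_i\wedge v_j\wedge v_l)$, where the wedge is the signed sum of six tensors. Put
$$\xi=\sum_{i,j}\left[\tfrac12b(w_i,w_j)\right]\delta_{ij}+\sum_{i,j,l}\left[\tfrac16\phi(w_i,w_j,w_l)\right]\gamma_{ijl},$$
where $[a]\in\{0,\dots,p-1\}$ represents $a\in\F_p$. Then $b_\xi=b$ and $\phi_\xi=\phi$. A symmetry $g$ permutes the basis and preserves $b$ and $\phi$, so $\bar g_*$ permutes the terms of each sum.
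\end{proof}

The next lemma lets us discard homology in the middle dimensions.

\begin{lem}\label{lem: trim}
Let $Z$ be a finite complex with $H_{k+1}(Z)$ free, and let $f:Z\to K$ be a $k$-connected map. Then $f$ extends to a simply connected finite complex $Z'\supset Z$ such that $H_k(Z')=H_{k+1}(Z')=0$ and $H_i(Z)\to H_i(Z')$ is an isomorphism for all other $i$.
\end{lem}

\begin{proof}
The homotopy fibre $F$ of $f$ is $(k-1)$-connected and of finite type. By \eqref{eq: numerics} and \eqref{eq: homology of K} we have $H_i(K)=0$ for $k\le i\le k+2$. The Serre exact sequence then shows that $H_i(F)\to H_i(Z)$ is an isomorphism for $i=k,k+1$. Let $A$ be the $(k+1)$-skeleton of a minimal cell structure on $F$ \cite[Proposition 4C.1]{Hat02}. Its reduced homology is concentrated in degrees $k$ and $k+1$. In these degrees it agrees with that of $F$, because $H_{k+1}(F)$ is free. Take $Z'$ to be the mapping cone of $A\to F\to Z$. The composite $A\to K$ is null-homotopic, so $f$ extends to $Z'$.
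\end{proof}

By the Pontryagin--Thom theorem, the bordism group of stably framed closed $d$-manifolds with a map to $K$ is $\pi_d^s\oplus\pi_d^s(K)$. The first coordinate is the class of the underlying framed manifold. We fix $\xi$ as in Lemma \ref{lem: class}.

\begin{lem}\label{lem: manifold}
The class $(0,\xi)$ is represented by a map $f:M\to K$, where $M$ is a closed simply connected stably framed smooth manifold with the following properties.
\begin{enumerate}[(i)]
\item The map $f$ induces isomorphisms on $H_i$ for $i<k$.
\item The only nonzero reduced homology groups of $M$ are $H_n(M)\cong H_{2n+1}(M)\cong V$ and $H_d(M)\cong\Z$.
\item If $H^n(M)$ is identified with $W$ by $f^*$, then \eqref{eq: forms} holds.
\end{enumerate}
\end{lem}

\begin{proof}
By surgery below the middle dimension \cite[Theorem 1.2]{Wal99}, the class is represented by a $k$-connected map $N\to K$. The homology of $N$ in degrees below $k$ is given by \eqref{eq: homology of K}. By Poincar\'e duality, $N$ has the homology listed in (ii) together with a free group $H_k(N)$. Let $N'$ be given by Lemma \ref{lem: trim}. The inclusion $N\to N'$ induces isomorphisms in integral homology and cohomology outside degree $k$, and both groups of $N'$ vanish in degree $k$. By naturality of the cap product, $N'$ is a Poincar\'e complex with the image of $[N]$ as fundamental class. The framing makes $N\to N'$ a normal map of degree one, with the trivial bundle over $N'$.

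This map is $k$-connected and $k$ is odd. Its surgery obstruction is therefore the Arf invariant of the quadratic form on $H_k(N)\otimes\Z/2$ given by self-intersections of framed immersed spheres. We claim that it is zero.

Perform framed surgeries on $n$-spheres representing a basis of $H_n(N)$. This kills $H_n$ and creates a free group $H_{n+1}$, which we kill by framed surgeries on a basis of $(n+1)$-spheres. By \eqref{eq: numerics}, these surgeries do not change $H_i$ for $n+2\le i\le k$, and they can be made disjoint from immersed spheres representing a basis of $H_k(N)$. The result is a $(k-1)$-connected framed manifold with the same quadratic form. So the obstruction equals the Kervaire invariant of the class of $N$ in $\pi_d^s$. That class is zero, which proves the claim.

By the fundamental theorem of simply connected surgery \cite[Chapter II]{Bro72}, the map $N\to N'$ is normally bordant to a homotopy equivalence $M\to N'$. Let $f$ be its composite with $N'\to K$. Then $f$ represents $(0,\xi)$ and satisfies (i) and (ii). Since $f_*[M]$ is the Hurewicz image of $\xi$, it also satisfies (iii).
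\end{proof}

\section{Self-equivalences and homeomorphisms}\label{sec: equivalences}

We keep $f:M\to K$ as in Lemma \ref{lem: manifold}. By \eqref{eq: forms}, a self-equivalence of $M$ multiplies both $b$ and $\phi$ by its degree. Hence the action on $H^n(M)$ defines a homomorphism $\E(M)\to\Aut^\pm(b,\phi)$.

\begin{lem}\label{lem: surjective}
The homomorphism $\E(M)\to\Aut^\pm(b,\phi)$ is surjective.
\end{lem}

\begin{proof}
Let $g\in\Aut^\pm(b,\phi)$. Since $\bar g_*\xi=\xi$, the maps $f$ and $\bar gf$ are framed bordant. Thus there are a compact framed $(2k+1)$-manifold $Z$, inclusions $j_0,j_1:M\to Z$ of its two boundary components, and a map $F:Z\to K$ with $Fj_0=f$ and $Fj_1=\bar gf$. By surgery in the interior of $Z$ we may assume that $F$ is $k$-connected.

Let $e\in\{0,1\}$. The map $j_e$ induces isomorphisms on $H_i$ for $i<k$, so $H_i(Z,j_eM)=0$ for $i<k$. By Lefschetz duality,
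$$H_i(Z,j_eM)\cong H^{2k+1-i}(Z,j_{1-e}M;\Z).$$
This group is therefore zero for $i>k+1$ and free for $i=k+1$. Also $H_i(M)=0$ for $k-1\le i\le k+1$. It follows that $H_{k+1}(Z)$ is free and that $j_e$ induces isomorphisms on $H_i$ for all $i\ne k,k+1$.

Apply Lemma \ref{lem: trim} to $F$. Both maps $j_e:M\to Z'$ are homology isomorphisms between simply connected complexes, hence homotopy equivalences. Put $h=j_0^{-1}j_1$. Since $F$ extends to $Z'$, we have $fh\simeq\bar gf$. So $h^*=g$ on $W$.
\end{proof}

For injectivity we use a minimal cell structure. By Lemma \ref{lem: manifold}(ii) we have $M\simeq X\cup e^d$, where $X$ has one vertex and its other cells have dimensions $n$, $n+1$, $2n+1$ and $2n+2$. The reduced homology of $X$ consists of two copies of $V$, in degrees $n$ and $2n+1$.

We will bound the homotopy groups of $X$ by means of the Goodwillie tower of the identity, and we recall what is needed from \cite{Goo03, Joh95}. A simply connected complex $X$ is the homotopy limit of a tower with layers $\Omega^\infty\mathbf D_r$, $r\ge1$, where
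$$\mathbf D_r=(\partial_r\wedge X^{\wedge r})_{hS_r}$$
and the spectrum $\partial_r$ is, non-equivariantly, a wedge of $(r-1)!$ spheres of dimension $1-r$. The map to the first stage is the stabilization $X\to\Omega^\infty\Sigma^\infty X$. Consequently $\pi_i(X)$ has a finite filtration whose quotients are subquotients of the groups $\pi_i(\mathbf D_r)$, the top quotient being the image of $\pi_i(X)$ in $\pi_i^s(X)$.

\begin{lem}\label{lem: gaps}
We have $\pi_i(X)=0$ for $i\in\{n+1,\ 2n+1,\ 2n+2,\ 3n+2\}$.
\end{lem}

\begin{proof}
The spectrum $\mathbf D_r$ is $r(n-1)$-connected and $4(n-1)\ge3n+2$, so only $r\le3$ matters. For these $r$ the order of $S_r$ is prime to $p$, and the stable homotopy groups of $X^{\wedge r}$ are finite $p$-groups. Hence $\pi_i(\mathbf D_r)$ is a quotient of a sum of copies of $\pi^s_{i+r-1}(X^{\wedge r})$.

By the K\"unneth formula, the reduced homology groups of $X^{\wedge r}$ are elementary abelian $p$-groups. Its homology decomposition \cite[Theorem 4H.3]{Hat02} therefore filters it by wedges of Moore spaces $S^a\cup_pe^{a+1}$, where $a$ runs over the degrees in which the reduced homology is nonzero. Let $\mathbb S/p$ be the mod $p$ Moore spectrum with bottom cell in dimension $0$. We conclude that $\pi_i(\mathbf D_r)$ can be nonzero only if $\pi_{i-c}(\mathbb S/p)\ne0$ for one of the numbers $c=a-r+1$. The values $c\le3n+2$ that occur are
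$$r=1:\ \ n,\ 2n+1;\qquad r=2:\ \ 2n-1,\ 2n,\ 3n,\ 3n+1;\qquad r=3:\ \ 3n-2,\ 3n-1,\ 3n.$$
The nonnegative differences $i-c$ are as follows.
$$\begin{array}{c|c|c|c}
i&r=1&r=2&r=3\\\hline
n+1&1&&\\
2n+1&n+1,\ 0&2,\ 1&\\
2n+2&n+2,\ 1&3,\ 2&\\
3n+2&2n+2,\ n+1&n+3,\ n+2,\ 2,\ 1&4,\ 3,\ 2
\end{array}$$
By \eqref{eq: stems}, in the range $j\le2n+2$ the group $\pi_j(\mathbb S/p)$ vanishes unless $j\in\{0,n-1,n,2n-1,2n\}$. Since $n\ge8$, the only entry of the table in this set is the $0$ in the second row. This proves the lemma for $i\ne2n+1$.

For $i=2n+1$ the table shows that both maps in
$$\pi_{2n+1}(X)\to\pi_{2n+1}^s(X)\to\pi_{2n+1}^s(X/X^{(n+1)})\cong H_{2n+1}(X)$$
are injective. It remains to see that their composite, the Hurewicz map, is zero. The group $H^{2n+1}(X)=H^{2n+1}(M)$ is Poincar\'e dual to $H^{n+1}(M)=\beta W$. If $\beta z$ pairs trivially with all products $x\cdot\beta y$ for $x,y\in W$, then $\phi(\cdot,\cdot,z)=0$ by \eqref{eq: forms}. Since the pair is centerless, this forces $z=0$. So these products span $H^{2n+1}(X)$. Products vanish on spherical classes, so the Hurewicz image is zero modulo $p$. As $H_{2n+1}(X)$ has exponent $p$, the image is zero.
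\end{proof}

\begin{lem}\label{lem: injective}
The homomorphism $\E(M)\to\Aut^\pm(b,\phi)$ is injective.
\end{lem}

\begin{proof}
We replace $M$ by the complex $X\cup e^d$. Let $h$ be a cellular self-equivalence acting trivially on $W$. It has degree $1$, because $\phi\ne0$ and $p$ is odd. It acts trivially on $\pi_n(X)=V$, so $h|_X:X\to X$ is homotopic to the identity on the $n$-skeleton. The obstructions to extending this homotopy over the remaining cells of $X$ lie in $\pi_{n+1}(X)$, $\pi_{2n+1}(X)$ and $\pi_{2n+2}(X)$. These groups vanish by Lemma \ref{lem: gaps}, so we may assume that $h$ is the identity on $X$.

On the top cell, $h$ now differs from the identity by an element $\zeta\in\pi_d(M)$. The image of $\zeta$ in $\pi_d(M,X)\cong H_d(M,X)\cong\Z$ is $\deg h-1=0$. Hence $\zeta$ comes from $\pi_d(X)$, which is zero by Lemma \ref{lem: gaps}. So $h$ is homotopic to the identity.
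\end{proof}

To pass to homeomorphisms we quote two facts about a closed simply connected topological manifold $M$ of dimension $d\ge6$. The first is the surgery exact sequence \cite[Chapter 10]{Wal99}, \cite{KS77}. For $j=0,1$ it reads
\begin{equation}\label{eq: surgery}
[\Sigma^{j+1}M_+,\GTop]\to L_{d+j+1}\to\mathcal S_\partial(M\times[0,1]^j)\to[\Sigma^jM_+,\GTop]\to L_{d+j}.
\end{equation}
Here $\mathcal S_\partial$ is the topological structure set relative to the boundary, and $L_i=\Z,0,\Z/2,0$ for $i\equiv0,1,2,3\pmod4$. The space $\GTop$ is connected and $\pi_i(\GTop)\cong L_i$ for $i>0$. On classes pulled back from the top cell, the first and last maps of \eqref{eq: surgery} are given by this isomorphism. The second fact is that pseudo-isotopic homeomorphisms of $M$ are isotopic. This is Cerf's theorem \cite{Cer70} in its topological form, for which see \cite{BLR75} and Pedersen's appendix there.

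\begin{lem}\label{lem: homeo}
The homomorphism $\MCG(M)\to\E(M)$ is an isomorphism.
\end{lem}

\begin{proof}
By Lemma \ref{lem: manifold}(ii), in the range $0<i<d$ we have $H^i(M;\Z/2)=0$, and $H^i(M;\Z)=0$ unless $i=n+1$ or $i=2n+2$. These two degrees are congruent to $1$ and $2$ modulo $4$, and $d$ is even. It follows that
$$H^i(M;\pi_i(\GTop))=0\quad(0<i<d),\qquad H^i(M;\pi_{i+1}(\GTop))=0\quad(i\ge0).$$
By obstruction theory, every class in $[M_+,\GTop]$ is pulled back from the top cell, and $[\Sigma M_+,\GTop]=0$. So for $j=0,1$ only the trivial class is sent to zero by the last map of \eqref{eq: surgery}. The first map of \eqref{eq: surgery} is surjective. Hence both structure sets consist of a single point.

For $j=0$ this says that every self-equivalence of $M$ is homotopic to a homeomorphism. Now let $h$ be a homeomorphism homotopic to the identity. A homotopy defines a self-equivalence of $M\times[0,1]$ which restricts to the identity at one end and to $h$ at the other. By the case $j=1$ it is homotopic, relative to the boundary, to a homeomorphism. So $h$ is pseudo-isotopic, and therefore isotopic, to the identity.
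\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: forms}]
The manifold $M$ of Lemma \ref{lem: manifold} is $(n-1)$-connected by the Hurewicz theorem, and it satisfies \eqref{eq: forms}. Lemmas \ref{lem: surjective} and \ref{lem: injective} show that $\E(M)\to\Aut^\pm(b,\phi)$ is an isomorphism. Lemma \ref{lem: homeo} does the same for $\MCG(M)\to\E(M)$.
\end{proof}

\section{Deduction of Theorem \ref{thm: main} and Corollary \ref{cor: main}}\label{sec: derivation}

We use the following result of Entin and Tsang \cite[Theorem 1 and Corollary 1.2]{ET24}: if $T$ is a finite group, then for every sufficiently large $m$ there is a subgroup $H\le S_m$ with $N_{S_m}(H)/H\cong T$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Choose $m\ge2$ and $H\le S_m$ with $N_{S_m}(H)/H\cong T$. Apply Definition \ref{def: forms} to $S=S_m$, with $\sigma=(1\,2)$ and $\tau=(1\,2\,\cdots\,m)$. By Lemmas \ref{lem: factors} and \ref{lem: symmetries}, the resulting pair of forms is centerless and permutational, and its symmetry group is isomorphic to $T$. Theorem \ref{thm: forms} gives a closed $(2p-3)$-connected smooth manifold $M$ of dimension $6p-4$ with
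$$\MCG(M)\cong\E(M)\cong N_{S_m}(H)/H\cong T.$$
For $p=5$ the dimension is $26$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
The preceding proof works for every prime $p\ge5$, and it gives $\dim_{\F_p}H^n(M)=12\,[S_m:H]$. It is therefore enough to make the index arbitrarily large. Let $m\ge5$ be large. If $|T|>2$, then $H$ is neither $S_m$ nor $A_m$, so its index is at least $m$. If $|T|=1$ or $|T|=2$, we may take $H=S_{m-1}$ or $H=S_{m-2}$ respectively, and again the index is at least $m$.
\end{proof}

\begin{thebibliography}{CMV20}

\bibitem[Ark90]{Ark90} M. Arkowitz, \emph{The group of self-homotopy equivalences---a survey}, in: Groups of self-equivalences and related topics, Lecture Notes in Math. 1425, Springer, 1990, 170--203.

\bibitem[BL05]{BL05} M. Belolipetsky and A. Lubotzky, \emph{Finite groups and hyperbolic manifolds}, Invent. Math. 162 (2005), 459--472.

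\bibitem[Ben22]{Ben22} M. Benkhalifa, \emph{Realisability of the group of self-homotopy equivalences and local homotopy theory}, Homology Homotopy Appl. 24 (2022).

\bibitem[Bro72]{Bro72} W. Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem[BLR75]{BLR75} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, with an appendix by E. Pedersen, Lecture Notes in Math. 473, Springer, 1975.

\bibitem[Cer70]{Cer70} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[CMV20]{CMV20} C. Costoya, D. M\'endez and A. Viruel, \emph{The group of self-homotopy equivalences of $A_n^2$-polyhedra}, J. Group Theory 23 (2020), 575--591.

\bibitem[CV14]{CV14} C. Costoya and A. Viruel, \emph{Every finite group is the group of self-homotopy equivalences of an elliptic space}, Acta Math. 213 (2014), 49--62.

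\bibitem[ET24]{ET24} A. Entin and C. Tsang, \emph{Normalizer quotients of symmetric groups and inner holomorphs}, arXiv preprint, August 2024.

\bibitem[Fru39]{Fru39} R. Frucht, \emph{Herstellung von Graphen mit vorgegebener abstrakter Gruppe}, Compositio Math. 6 (1939), 239--250.

\bibitem[Goo03]{Goo03} T. G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

\bibitem[Hat02]{Hat02} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem[Joh95]{Joh95} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995), 1295--1321.

\bibitem[Kah76]{Kah76} D. W. Kahn, \emph{Realization problems for the group of homotopy classes of self-equivalences}, Math. Ann. 220 (1976), 37--46.

\bibitem[KS77]{KS77} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

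\bibitem[Koj88]{Koj88} S. Kojima, \emph{Isometry transformations of hyperbolic $3$-manifolds}, Topology Appl. 29 (1988), 297--307.

\bibitem[Kre99]{Kre99} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999), 707--754.

\bibitem[Mar94]{Mar94} K. Maruyama, \emph{Finite complexes whose self-homotopy equivalence groups realize the infinite cyclic group}, Canad. Math. Bull. 37 (1994), 534--536.

\bibitem[Oka80]{Oka80} S. Oka, \emph{Finite complexes whose self-homotopy equivalences form cyclic groups}, Mem. Fac. Sci. Kyushu Univ. Ser. A 34 (1980), 171--181.

\bibitem[Pup95]{Pup95} V. Puppe, \emph{Simply connected $6$-dimensional manifolds with little symmetry and algebras with small tangent space}, in: Prospects in topology, Ann. of Math. Stud. 138, Princeton University Press, 1995, 283--302.

\bibitem[Tod62]{Tod62} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, Princeton University Press, 1962.

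\bibitem[Wal99]{Wal99} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
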